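\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\Sb}{\mathbb S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cF}{\mathcal F}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\xin}{\xi^{\rm in}}

\title[Cauchy projections and vortex patches]
{Cauchy projections and singularity formation\\ for vortex patches of critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A vortex patch of the planar Euler equation keeps a $C^{1,\alpha}$ boundary for all time if it has one initially. We show that global regularity fails at the endpoint. The Cauchy projection on a curve depends holomorphically on the tangent vector in the Wiener algebra. Hence contour dynamics is locally well posed, with Lipschitz velocity, for curves whose tangent vector has an absolutely convergent Fourier series. We construct patches, $C^1$-close to the disk and real-analytic except at one boundary point, that stay in this class for $0\le t<2\pi$ and become singular at $t=2\pi$. The initial tangent vector can be taken Dini continuous and in the Besov space $B^1_{1,1}$. If the Dini condition is dropped, we can also arrange that the patch at time $2\pi$ is not a Lipschitz domain.
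\end{abstract}

\maketitle

\section{Introduction}\label{s1}

A vortex patch is a solution of the planar Euler equation whose vorticity is the indicator function of a moving domain $\Omega_t$. It exists uniquely for all time by Yudovich \cite{Yu}, but its velocity $u$ is in general only log-Lipschitz, and this theory says little about the boundary. In this paper, we study the boundary through its Cauchy projection and prove that a boundary of critical regularity can become singular in finite time.

Majda \cite{Maj} suggested that smooth patches might develop singularities. Approximate equations near the disk were examined by Constantin and Titi \cite{CT} and Alinhac \cite{Al}. Chemin \cite{Ch} then proved that $C^{1,\alpha}$ boundaries persist for every $0<\alpha<1$, and other proofs were given by Bertozzi and Constantin \cite{BC} and Serfati \cite{Se}. Kiselev and Luo \cite{KL} obtained the same for $W^{2,p}$ with $1<p<\infty$ and showed that the problem is ill posed in $C^2$. All the positive results use some H\"older regularity of the tangent. On the other side, patches that are singular from the start were studied by Danchin \cite{Da} and Elgindi and Jeong \cite{EJ}, and Elgindi and Jo \cite{EJo} proved that an acute corner becomes a cusp instantly.

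Between these two regimes lie the endpoint conditions on the tangent vector that still make $u$ Lipschitz, such as Dini continuity or membership in a critical Besov algebra. For vorticities in critical Besov spaces, global regularity is a theorem of Vishik \cite{Vi}. To our knowledge, the corresponding question for patch boundaries has remained open. We answer it in the negative.

Let $\Sb=\{z=e^{ix}\}$ be the unit circle, and let $A$ be the Wiener algebra of absolutely convergent Fourier series on $\Sb$. We denote by $\cU\subset A$ the set of tangent vectors $\xi=\partial_x\gamma\in A$ of positively oriented $C^1$ embeddings $\gamma:\Sb\to\mathbb C$. The norm of $A$ is invariant under $x\mapsto nx$, so this class is critical. It is a class of well-posedness in the following sense.

\begin{theorem}\label{thm1}
On $\cU$, the Lagrangian motion of the boundary is an ordinary differential equation $\dot\xi=V(\xi)$ with a real-analytic vector field $V$. Hence every $\xin\in\cU$ generates a unique local solution in $\cU$, which depends real-analytically on $\xin$. As long as it exists, it describes the Yudovich solution, and $u(t)$ is Lipschitz, locally uniformly in $t$.
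\end{theorem}

Our main result says that these solutions need not be global. We write $B_1=B^1_{1,1}(\Sb)$ for the Besov space, which is contained in $A$. The unit disk corresponds to $\xi=iz$.

\begin{theorem}\label{thm2}
For every $\varepsilon>0$, there is a Dini continuous $\xin\in\cU\cap B_1$, real-analytic on $\Sb\setminus\{1\}$ and with $\sup|\xin-iz|<\varepsilon$, whose patch has the following properties.
\begin{enumerate}
\item The solution exists in $\cU$ for $0\le t<2\pi$.
\item $\liminf_{t\uparrow2\pi}\,(2\pi-t)\Lip u(t)\ge1$, and $u(2\pi)$ is not Lipschitz.
\item The unit tangent fields of $\partial\Omega_t$ for $0\le t<2\pi$ have no common modulus of continuity.
\end{enumerate}
\end{theorem}

If we give up the Dini condition but keep the Besov condition, we can make the singularity visible in the shape of the final domain.

\begin{theorem}\label{thm3}
For every $\varepsilon>0$, there is $\xin\in\cU\cap B_1$, real-analytic on $\Sb\setminus\{1\}$ and with $\sup|\xin-iz|<\varepsilon$, such that {\rm(1)--(3)} hold and $\Omega_{2\pi}$ is not a Lipschitz domain.
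\end{theorem}

The method starts from the work of Matsuzaki \cite{Mat} on Weil--Petersson curves. There, $\log\gamma'$ is shown to be a holomorphic coordinate, with values in a critical Besov space, on a product of two integrable Teichm\"uller spaces. The derivative of this coordinate identifies the two factors with the ranges of the Cauchy projections pulled back by $\gamma$. As a consequence, these projections depend holomorphically on $\gamma$ in the operator norm, including in the case of $B_1$. Results of this type go back to Coifman and Meyer \cite{CM}.

We take two things from \cite{Mat}. One is to regard the pulled-back Cauchy projection as a holomorphic function on a critical space of tangent vectors. The other is to follow separately the two Szeg\"o components of a variation of the curve. Our equation also involves products, so the space has to be an algebra. We use $A$ rather than $B_1$ because the holomorphic dependence then has a short direct proof. The Wiener algebra has been used for other interface problems, for example in \cite{CCGS}.

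There are three difficulties: (i) the equation must be controlled along perturbations that are not small in $A$; (ii) the nonlinear system that governs these perturbations must be solved; (iii) infinitely many of them must be added without producing a singularity before time $2\pi$.

Section \ref{s4} deals with (i). We spread a perturbation over a range of frequencies of logarithmic length $L$. As $L\to\infty$, the larger frequency in a product absorbs the smaller one, and the Cauchy projection can be computed explicitly. Sections \ref{s5} and \ref{s6} deal with (ii). The tangent vector at a marked particle turns out to be an \emph{affine} function of the amplitude of the perturbation, even for large amplitudes. For the disk it is
\[
ie^{it/2}+s\,i(1-e^{it/2}),
\]
which vanishes at $t=2\pi$ when the amplitude $s$ reaches $1/2$. Section \ref{s7} deals with (iii), and the proofs of Theorems \ref{thm2} and \ref{thm3} are completed in Section \ref{s8}. Theorem \ref{thm1} is proved in Section \ref{s3}.

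Several ingredients have precedents. Data that vary slowly in the logarithm of the scale are central to Elgindi's blow-up theorem \cite{El}, where they lead to a solvable model of the kind introduced by Constantin, Lax and Majda \cite{CLM}. Effective equations in the logarithmic scale for corners of patches appear in \cite{EJ,EJo}. The periodic rotation of small-scale perturbations by the Hilbert transform, which accounts for the time $2\pi$, is the mechanism of \cite{KL}. Superpositions of infinitely many scales are used by Bourgain and Li \cite{BL} and by C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ}.

\section{The Wiener algebra and embeddings of the circle}\label{s2}

We express the condition that a curve is embedded as an invertibility condition in a Banach algebra.

Let $A^{(2)}$ be the Wiener algebra of $\Sb\times\Sb$, with variables $(z,w)$. On both $A$ and $A^{(2)}$, the norm $\Vert\cdot\Vert$ is the sum of the absolute values of the Fourier coefficients. By Wiener's lemma, an element without zeros is invertible. Let $A_0\subset A$ be the subspace of functions with mean zero.

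\begin{definition}
For $\xi\in A_0$ and a function $\gamma$ with $\partial_x\gamma=\xi$, we set
\[
E\xi(z,w)=iw\,\frac{\gamma(w)-\gamma(z)}{w-z},\qquad E\xi(z,z)=\xi(z).
\]
We define $\Pi:A^{(2)}\to A$ by $\Pi(z^jw^k)=z^{j+k}$ for $k<0$ and $\Pi(z^jw^k)=0$ for $k\ge0$.
\end{definition}

For $n\ge1$, we have
\begin{equation}\label{E}
E(z^n)=\frac1n\sum_{k=1}^nz^{n-k}w^k,\qquad
E(z^{-n})=\frac1n\sum_{k=0}^{n-1}z^{k-n}w^{-k}.
\end{equation}
Thus $E:A_0\to A^{(2)}$ and $\Pi$ are linear contractions. For smooth $K$,
\begin{equation}\label{Pi}
\Pi K(z)=-\frac1{2\pi i}\int_{\Sb}\frac{K(z,w)-K(z,z)}{w-z}\,dw.
\end{equation}

The map $\gamma$ is a $C^1$ embedding if and only if $E\xi$ has no zeros. Its orientation is the winding number of $\xi$, which is locally constant on the set of such $\xi$. Hence $\cU$ is open in $A_0$, and $\xi\mapsto1/E\xi$ is a holomorphic map $\cU\to A^{(2)}$. The Neumann series gives the following quantitative form.

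\begin{lemma}\label{neumann}
If $\xi\in\cU$ and $\Vert1/E\xi\Vert\le C$, then every $\eta\in A_0$ with $\Vert\eta-\xi\Vert\le1/(2C)$ belongs to $\cU$ and satisfies $\Vert1/E\eta\Vert\le2C$.
\end{lemma}

We use the description of $B_1$ as the space of functions $\Phi_1+\overline{\Phi_2}$ on $\Sb$, where the $\Phi_j$ are holomorphic in the unit disk $\mathbb D$ and $\Phi_j''\in L^1(\mathbb D)$. Then $\Phi_j'$ lies in the Hardy space $H^1$, and $B_1\subset A$ by Hardy's inequality. A function is \emph{Dini continuous} if its modulus of continuity $\omega$ satisfies $\int_0^1\omega(s)\,ds/s<\infty$.

\section{The Cauchy projection and contour dynamics}\label{s3}

In this section, we write the motion of the boundary in terms of the Cauchy projection and prove Theorem \ref{thm1}.

Suppose first that $\xi\in\cU$ and $h$ are smooth. Let $\Omega$ be the domain bounded by $\gamma$, and put
\[
\mathcal Ch(\zeta)=\frac1{2\pi i}\int_{\Sb}\frac{h(w)\,d\gamma(w)}{\gamma(w)-\zeta}.
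\]
The boundary values of $\mathcal Ch$ at $\gamma(z)$ from the inside and from the outside are denoted by $P^+_\xi h(z)$ and $-P^-_\xi h(z)$. The Plemelj formula gives $P^+_\xi h+P^-_\xi h=h$. The following is the counterpart in $A$ of \cite[Theorem 1.4]{Mat}.

\begin{proposition}\label{cauchy}
We have $P^-_\xi h=\Pi\,[\,h(w)\xi(w)/E\xi\,]$. Consequently, $\xi\mapsto P^\pm_\xi$ extend to holomorphic maps from $\cU$ to the bounded operators on $A$.
\end{proposition}

\begin{proof}
Put $K_0=\xi(w)/E\xi$, so that $d\gamma(w)/(\gamma(w)-\gamma(z))=K_0\,dw/(w-z)$. Since $\mathcal C1=0$ outside $\Omega$, formula \eqref{Pi} gives
\[
P^-_\xi h(z)=-\frac1{2\pi i}\int_{\Sb}\frac{(h(w)-h(z))K_0}{w-z}\,dw
=\Pi[h(w)K_0](z)-h(z)\,\Pi K_0(z).
\]
Again by \eqref{Pi}, $-\Pi K_0$ is the degree in $w$ of the function $(\gamma(w)-\gamma(z))/(w-z)$, which has no zeros. This function is symmetric in $z$ and $w$. Its restriction $\xi/(iz)$ to the diagonal has degree zero because $\gamma$ is positively oriented. Hence $\Pi K_0=0$. The last assertion follows from the holomorphy of $1/E\xi$.
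\end{proof}

\begin{definition}
For $\xi\in\cU$, we set
\[
S(\xi)=P^-_\xi(\bar\xi/\xi)=\Pi\,[\,\bar\xi(w)/E\xi\,],\qquad
V(\xi)=\tfrac i2\,\overline{\xi\,S(\xi)}.
\]
\end{definition}

The map $V$ is real-analytic. On the set where $\Vert\xi\Vert\le C$ and $\Vert1/E\xi\Vert\le C$, it is bounded and Lipschitz with constants depending only on $C$.

The velocity $u$ induced by the vorticity $1_\Omega$ is given in complex notation by
\[
\overline{u(\zeta)}=\frac1{2\pi i}\int_\Omega\frac{dA(\zeta')}{\zeta-\zeta'}.
\]

\begin{proposition}\label{velocity}
For $\xi\in\cU$, we have $\partial_x(u\circ\gamma)=V(\xi)$ and $\Lip u\le1+\frac12\Vert S(\xi)\Vert$. In particular, $V(\xi)\in A_0$.
\end{proposition}

\begin{proof}
Let $\xi$ be smooth. The Cauchy--Pompeiu formula gives $2i\bar u=\bar\zeta\,1_\Omega-\mathcal C\bar\gamma$. After an integration by parts, we have off the curve
\[
2i\,\partial_{\bar\zeta}\bar u=1_\Omega,\qquad 2i\,\partial_\zeta\bar u=-\mathcal C(\bar\xi/\xi).
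\]
Taking boundary values from the outside, we obtain $2i\,\partial_x(\bar u\circ\gamma)=\xi S(\xi)$. The maximum principle on each side gives $|\mathcal C(\bar\xi/\xi)|\le1+\Vert S(\xi)\Vert$, and the Lipschitz bound follows.

A general $\xi\in\cU$ is a limit in $A_0$ of smooth elements. The corresponding velocities converge uniformly, so both statements pass to the limit.
\end{proof}

We recall the content of Yudovich's theorem (see \cite{Yu} and \cite[Chapter 8]{MB}). The Euler equation with initial vorticity $1_{\Omega_0}$ has a unique global weak solution with bounded, compactly supported vorticity. The velocity is continuous in $(t,\zeta)$. Its flow $X_t$ is a continuous family of homeomorphisms of $\mathbb C$, and the vorticity at time $t$ is the indicator function of $\Omega_t=X_t(\Omega_0)$.

\begin{proof}[Proof of Theorem \ref{thm1}]
The equation
\begin{equation}\label{ode}
\dot\xi=V(\xi),\qquad\text{that is,}\qquad 2i\,\partial_t\bar\xi=\xi\,S(\xi),
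\end{equation}
has a unique local solution in $\cU$, with real-analytic dependence on the initial value, by Picard's theorem. It determines $\gamma(t)$ up to translation. We fix the translation by $\partial_t\gamma(t,1)=u(t,\gamma(t,1))$, whose right-hand side depends only on $\xi(t)$.

Proposition \ref{velocity} shows that $\partial_t\gamma=u(t)\circ\gamma$ and that $u(t)$ is Lipschitz, locally uniformly in $t$. The flow of $u$ therefore carries $\partial\Omega_0$ to $\partial\Omega_t$, and hence $\Omega_0$ to $\Omega_t$. So $1_{\Omega_t}$ is the Yudovich solution, and $\gamma(t)=X_t\circ\gamma(0)$.
\end{proof}

For example, $S(iz)=-z^{-2}$, and the rotating disk is the solution $\xi=ie^{it/2}z$.

\section{Perturbations spread over many scales}\label{s4}

We introduce a family of perturbations depending on a large parameter $L$, and compute $V$ on them up to an error that tends to zero in $A$.

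For $L\ge1$, put $\varrho=1-e^{-L}$ and
\[
Z_L(z)=-\frac1L\log(1-\varrho z)=\sum_{n\ge1}p_nz^n,\qquad p_n=\frac{\varrho^n}{nL}.
\]
The $p_n$ decrease and have sum $1$. We divide $[0,1)$ into consecutive half-open intervals $I_1,I_2,\dots$ of lengths $p_1,p_2,\dots$, and set $n(r)=n$ for $r\in I_n$. Since $p_n\le1/L$, we have $n(r)\ge rL$. The variable $r$ serves as a normalized logarithm of the frequency.

\begin{definition}
For $a\in L^1[0,1]$, let $J^\pm a=\int_0^1a(r)z^{\pm n(r)}\,dr$. For a pair $a=(a_+,a_-)$ in $Y=L^1[0,1]\oplus L^1[0,1]$, with the sum norm, let
\[
Ja=J^+a_++J^-a_-,\qquad \langle a\rangle(r)=\int_0^r(a_++a_-).
\]
\end{definition}

The operator $J:Y\to A_0$ depends on $L$ and is a contraction. The two summands of $Ja$ are its Szeg\"o components. We have $Ja(1)=\langle a\rangle(1)$, $J^+1=Z_L$, and $\overline{Ja}=J(\overline{a_-},\overline{a_+})$.

We say that $K\in A^{(2)}$ has degree at most $m$ if it involves only monomials $z^jw^k$ with $|j|+|k|\le m$, and similarly in $A$.

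\begin{lemma}\label{absorb}
Let $I=[s,s')\subset[0,1)$ and $U^\pm=J^\pm1_I$. Suppose that $h\in A$ and $K\in A^{(2)}$ have degree at most $n(s)$. Then:
\begin{enumerate}
\item[(a)] $\Vert hU^\pm-h(1)U^\pm\Vert\le2\Vert h\Vert/L$;
\item[(b)] $\Vert K\,EU^\pm-K(1,1)\,EU^\pm\Vert\le6\Vert K\Vert/L$;
\item[(c)] if $W^\pm$ denotes either $EU^\pm$ or $U^\pm(w)$, then
\[
\Vert\Pi[KW^+]\Vert\le8\Vert K\Vert/L,\qquad
\Vert\Pi[KW^-]-K(1,1)U^-\Vert\le8\Vert K\Vert/L.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $h$ and $K$ are monomials. Put $m=n(s)$ and $d_n=|I\cap I_n|$, so that $U^\pm=\sum d_nz^{\pm n}$. The sequence $d_n$ vanishes for $n<m$, is unimodal, and satisfies $d_n\le1/(nL)$. Hence
\begin{equation}\label{dn}
\Vert(z-1)U^\pm\Vert=\sum_n|d_n-d_{n-1}|\le\frac2{mL},\qquad
\sum_n\frac{d_n}n\le\frac2{mL}.
\end{equation}
The first inequality, applied at most $m$ times, gives (a).

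By \eqref{E}, both $z^{\pm1}E(z^{\pm n})$ and $w^{\pm1}E(z^{\pm n})$ differ from $E(z^{\pm(n+1)})$ by $2/(n+1)$ in norm. Together with \eqref{dn}, this shows that $(z-1)EU^\pm$ and $(w-1)EU^\pm$ have norm at most $6/(mL)$. This gives (b).

For $W^\pm=EU^\pm$, statement (c) follows from (b), \eqref{dn}, and the identities $\Pi E(z^n)=0$ and $\Pi E(z^{-n})=(1-1/n)z^{-n}$.

Finally, let $W^\pm=U^\pm(w)$ and $K=z^jw^k$. Every exponent of $w$ in $KW^+$ is nonnegative, so $\Pi[KW^+]=0$. Every exponent of $w$ in $KW^-$ is negative, except possibly in one term, whose coefficient is $d_m\le1/L$. Thus $\Pi[KW^-]$ is within $1/L$ of $z^{j+k}U^-$, and (a) applies.
\end{proof}

From now on, $o(1)$ denotes a term whose norm tends to zero as $L\to\infty$.

\begin{proposition}\label{product}
Let $h_1,h_2\in A$, $K_1,K_2\in A^{(2)}$ and $a,b\in Y$. Then
\begin{align}
(h_1+Ja)(h_2+Jb)&=h_1h_2+J(\beta a+\alpha b)+o(1),\label{p1}\\
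(K_1+EJa)(K_2+EJb)&=K_1K_2+EJ(\beta a+\alpha b)+o(1),\label{p2}\\
\Pi\big[(h_1+Ja)(w)\,(K_2+EJb)\big]&=\Pi[h_1(w)K_2]+J^-(\beta a_-+\alpha b_-)+o(1).\label{p3}
\end{align}
In each line, $\alpha=\langle a\rangle+\alpha_0$ and $\beta=\langle b\rangle+\beta_0$, where $\alpha_0$ is $h_1(1)$ or $K_1(1,1)$ and $\beta_0$ is $h_2(1)$ or $K_2(1,1)$, according to the factors that occur. The errors are uniform on compact sets of the data.
\end{proposition}

\begin{proof}
Each error is a bilinear function of the data in the two factors, with norm bounded independently of $L$. It therefore suffices to prove convergence on a dense set. We take trigonometric polynomials $h_j$ and $K_j$, and step functions $a_\pm$ and $b_\pm$ that have rational break points and vanish near $0$.

Since $n(s)\to\infty$ for $s>0$, Lemma \ref{absorb} applies to the products of a polynomial with a term containing $J$. They produce the terms with $\alpha_0$ and $\beta_0$.

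It remains to treat the product of the two terms containing $J$. Divide $[0,1)$ into $M$ equal cells on which $a$ and $b$ are constant, and expand the product over pairs of cells. The pairs of equal cells contribute $O(1/M)$ in total.

If a cell $I'$ lies to the left of a cell $I=[s,s')$, then $J^\pm1_{I'}$ and $EJ^\pm1_{I'}$ have degree at most $n(s)$. Their values at $1$ and at $(1,1)$ equal $|I'|$. By Lemma \ref{absorb}, the factor belonging to $I'$ may be replaced by the number $|I'|$ with an error $O(1/L)$. In \eqref{p3}, only the negative component of the factor belonging to $I$ remains.

Summing over $I'$ gives the value of $\langle a\rangle$ or $\langle b\rangle$ at the left end of $I$, which is within $O(1/M)$ of its value at any point of $I$. The total error is thus $O(1/M)+O(M^2/L)$. We let $L\to\infty$ and then $M\to\infty$.
\end{proof}

We apply these rules to the vector field. No smallness of $a$ is required.

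\begin{proposition}\label{reduction}
Let $\xi\in\cU$ and $a\in Y$, and suppose that $F=\xi(1)+\langle a\rangle$ has no zeros on $[0,1]$. Put
\begin{equation}\label{qsigma}
q=F\,\overline{a_+}-\bar F\,a_-,\qquad \sigma(r)=S(\xi)(1)+\int_0^r\frac q{F^2}.
\end{equation}
Then $\eta=\xi+Ja$ belongs to $\cU$ for large $L$, and
\begin{align}
1/E\eta&=1/E\xi-EJ(a/F^2)+o(1),\label{inverse}\\
\eta\,S(\eta)&=\xi\,S(\xi)+J\big(\sigma a_+,\ \sigma a_-+q/F\big)+o(1).\label{field}
\end{align}
These statements hold uniformly on compact sets of such pairs $(\xi,a)$.
\end{proposition}

\begin{proof}
Put $b=-a/F^2$. Then $1/\xi(1)+\langle b\rangle=1/F$, and \eqref{p2} gives
\[
(E\xi+EJa)(1/E\xi+EJb)=1+EJ(a/F+Fb)+o(1)=1+o(1).
\]
Hence $E\eta$ is invertible for large $L$, and \eqref{inverse} holds. The same argument applies uniformly to the compact family $1_{[0,s]}a$, $0\le s\le1$. This joins $\xi$ to $\eta$ through embeddings, so $\eta\in\cU$.

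Since $\bar\eta=\bar\xi+J(\overline{a_-},\overline{a_+})$, formulas \eqref{p3} and \eqref{inverse} yield
\[
S(\eta)=S(\xi)+J^-\big(\overline{a_+}/F+\bar Fb_-\big)+o(1)=S(\xi)+J^-(q/F^2)+o(1).
\]
Multiplying by $\eta$ and using \eqref{p1}, we obtain \eqref{field}.
\end{proof}

\section{The reduced equation}\label{s5}

If $\xi(t)$ solves \eqref{ode}, then \eqref{field} shows that $\xi(t)+Ja(t)$ is an approximate solution provided that
\begin{equation}\label{reduced}
2i\,\partial_t\overline{a_-}=\sigma a_+,\qquad
2i\,\partial_t\overline{a_+}=\sigma a_-+q/F.
\end{equation}
This system is nonlinear and nonlocal in $r$, since $F$, $q$ and $\sigma$ depend on $a$. We solve it for initial values of the form $(c/2,\bar c/2)$.

Set $T=2\pi$. Let $\cF$ be the set of complex functions $f\in C^1[0,T]$ that have no zeros and satisfy $\im f(0)=1$.

\begin{definition}
For $f\in\cF$ and $c\in\mathbb C$, let $G_cf$ be the solution $g\in C^1[0,T]$ of
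\begin{equation}\label{G}
\bar f\,\dot g-\dot f\,\bar g=\tfrac c2\,e^{it/2},\qquad g(0)=\re c.
\end{equation}
We call $(f,c)$ \emph{admissible} if $f+rG_cf$ has no zeros for $0\le r\le1$.
\end{definition}

Equation \eqref{G} is linear over $\mathbb R$ with continuous coefficients. Thus $G_cf$ is real-linear in $c$ and continuous in $f$ for the $C^1$ norm, and admissibility is an open condition.

\begin{lemma}\label{line}
Let $g=G_cf$ and $s\in\mathbb R$.
\begin{enumerate}
\item[(a)] $\im(\bar fg)=-\re(ce^{it/2})$. In particular, $f(t)+sg(t)\ne0$ at every $t$ for which $\re(ce^{it/2})\neq0$.
\item[(b)] If $f+sg$ has no zeros, then $f+sg\in\cF$ and $G_c(f+sg)=g$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two sides of the identity in (a) agree at $t=0$. They have the same derivative, because
\[
\partial_t\im(\bar fg)=\im(\bar f\dot g-\dot f\bar g)=\tfrac12\im(ce^{it/2}).
\]
The second assertion of (a) holds since $\im(\bar fg)$ does not change when $f$ is replaced by $f+sg$. The left-hand side of \eqref{G} does not change either, and $g(0)$ is real. This gives (b).
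\end{proof}

A solution $\xi$ of \eqref{ode} is called \emph{normalized} if it exists in $\cU$ on $[0,T]$ and its \emph{marked tangent} $f(t)=\xi(t,1)$ belongs to $\cF$.

\begin{proposition}\label{solve}
Let $\xi$ be a normalized solution with marked tangent $f$. Suppose that $(f,c)$ is admissible, and put $g=G_cf$. Then \eqref{reduced} has a solution $a(t,r)$ on $[0,T]\times[0,1]$, continuous together with $\partial_ta$, such that
\[
a(0,r)=(c/2,\bar c/2),\qquad F(t,r)=f(t)+rg(t).
\]
Moreover, for each $N>0$ there are $c_N,C_N>0$ with the following property. If $0<T'\le T$, $\Vert f\Vert_{C^1[0,T']}\le N$, $|f|\ge1/N$ on $[0,T']$, and $|c|\le c_N$, then
\begin{equation}\label{small}
\Vert a(t)\Vert_Y+\Vert a(t)/F^2\Vert_Y\le C_N|c|\qquad(0\le t\le T').
\end{equation}
\end{proposition}

\begin{proof}
We first prescribe the three coefficients by
\[
F=f+rg,\qquad q=i\bar c\,e^{-it/2},\qquad \sigma=2i\,\partial_t\bar F/F.
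\]
Then \eqref{reduced} is a real-linear system of ordinary differential equations in $t$ for each $r$. Let $a$ be its solution with the given initial value. We have to check that $F$, $q$ and $\sigma$ agree with the functions formed from $a$ in Proposition \ref{reduction}.

By \eqref{ode}, $\sigma(t,0)=S(\xi(t))(1)$. By the complex conjugate of \eqref{G},
\[
\partial_r\sigma=\frac{2i\,(f\,\partial_t\bar g-g\,\partial_t\bar f)}{F^2}=\frac q{F^2}.
\]
This is the second relation in \eqref{qsigma}.

Differentiating $2i\,\partial_t\bar F=\sigma F$ in $r$, we obtain $2i\,\partial_t\bar g=\sigma g+q/F$. The sum $a_++a_-$ satisfies the same equation by \eqref{reduced}, and it has the same initial value $\re c$. Hence $a_++a_-=g$, that is, $F=f+\langle a\rangle$.

Finally, put $\tilde q=F\overline{a_+}-\bar Fa_-$. Using $2i\,\partial_tF=-\bar\sigma\bar F$ and $2i\,\partial_ta_-=-\bar\sigma\,\overline{a_+}$, we have
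\[
2i\,\partial_t\tilde q
=-\bar\sigma\bar F\,\overline{a_+}+(\sigma Fa_-+q)-\sigma Fa_-+\bar\sigma\bar F\,\overline{a_+}
=q=2i\,\partial_tq.
\]
At $t=0$, we have $\tilde q=i\bar c\,\im F(0,r)=i\bar c=q$. Thus $\tilde q=q$, which is the first relation in \eqref{qsigma}.

Under the hypotheses of the last assertion, \eqref{G} gives $\Vert g\Vert_{C^1[0,T']}\le C|c|$, where $C$ depends only on $N$. For small $|c|$, the functions $1/F$ and $\sigma$ are then bounded on $[0,T']\times[0,1]$ in terms of $N$. Gronwall's inequality applied to \eqref{reduced} gives \eqref{small}.
\end{proof}

\section{Displacement of the marked tangent}\label{s6}

We now pass from the reduced equation to true solutions. The result is that the marked tangent can be moved from $f$ to $f+G_cf$ with any prescribed accuracy.

\begin{proposition}\label{move}
Let $\xi$, $f$, $c$, $g$ and $a$ be as in Proposition \ref{solve}. For all large $L$, the solution $\xi^L$ of \eqref{ode} with
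\[
\xi^L(0)=\xi(0)+\re(cZ_L)
\]
is normalized. As $L\to\infty$, the following hold uniformly for $0\le t\le T$.
\begin{enumerate}
\item[(a)] The marked tangent of $\xi^L$ tends to $f+g$ in $C^1[0,T]$.
\item[(b)] $\Vert\xi^L-\xi\Vert+\Vert1/E\xi^L-1/E\xi\Vert\le\Vert a(t)\Vert_Y+\Vert a(t)/F^2\Vert_Y+o(1)$.
\item[(c)] The function $\int_0^x(\xi^L-\xi)(t,e^{iy})\,dy$ and its $t$-derivative tend to zero uniformly for $0\le x\le2\pi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $\eta(t)=\xi(t)+Ja(t)$, so that $\eta(0)=\xi(0)+\re(cZ_L)$. The pairs $(\xi(t),a(t))$ form a compact set. By Proposition \ref{reduction}, $\eta(t)\in\cU$ for large $L$, and $\Vert\eta(t)\Vert$ and $\Vert1/E\eta(t)\Vert$ are bounded by a constant $C$ independent of $t$ and $L$. By \eqref{field} and \eqref{reduced},
\[
\dot\eta-V(\eta)=o(1)\qquad\text{uniformly on }[0,T].
\]

By Lemma \ref{neumann}, the ball of radius $1/(2C)$ about $\eta(t)$ lies in $\cU$. On this ball, $V$ is bounded and Lipschitz with constants independent of $t$ and $L$. Gronwall's inequality shows that, for large $L$, the solution $\xi^L$ stays in these balls up to time $T$, and that $\xi^L-\eta=o(1)$. The equation then gives $\partial_t(\xi^L-\eta)=o(1)$ as well. The solution is normalized because the initial perturbation is real-valued.

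Statement (a) follows from $\eta(t,1)=f(t)+g(t)$, and (b) follows from \eqref{inverse}. For (c), note that every $b\in Y$ satisfies
\[
\Big|\int_0^xJb(e^{iy})\,dy\Big|\le2\int_0^1\frac{|b_+(r)|+|b_-(r)|}{n(r)}\,dr.
\]
Since $n(r)\ge\max(1,rL)$, the right-hand side tends to zero uniformly on compact subsets of $Y$. We apply this to $a(t)$ and $\partial_ta(t)$.
\end{proof}

We call the passage from $\xi$ to $\xi^L$ a \emph{move} with parameter $c$. The next lemma bounds its effect on the initial curve independently of $L$.

\begin{lemma}\label{ZL}
For $L\ge1$, we have $\Vert Z_L\Vert=1$, $\int_{\mathbb D}|Z_L''|\,dA\le\pi$, and $|\im Z_L|\le\pi/(2L)$ on $\Sb$. The modulus of continuity $\omega_L$ of $x\mapsto\im Z_L(e^{ix})$ satisfies $\int_0^1\omega_L(s)\,ds/s\le1+\pi$. The functions $Z_L$ are holomorphic and locally uniformly bounded on $\mathbb C\setminus[1,\infty)$.
\end{lemma}

\begin{proof}
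We have $\int_{\mathbb D}|Z_L''|\,dA=-(\pi/L)\log(1-\varrho^2)\le\pi$. Since $|\arg(1-\varrho z)|\le\pi/2$ and $|Z_L'|\le e^L/L$ on $\Sb$, we obtain $\omega_L(s)\le\min(\pi,e^Ls)/L$. Splitting the integral at $s=e^{-L}$ gives the bound $1/L+\pi$. The other statements are immediate from the definition.
\end{proof}

\section{Construction of the initial curves}\label{s7}

Fix $\varepsilon>0$, and choose $k_0$ with $6(2/3)^{k_0}<\varepsilon/2$. We start from the rotating disk $\xi_0=ie^{it/2}z$ and make infinitely many moves. The $j$-th move passes from $\xi_j$ to $\xi_{j+1}$ and has parameters $c_j$ and $L_j$. Let $f_j$ be the marked tangent of $\xi_j$.

The moves are grouped into blocks. Let $\phi_k$ be the marked tangent at the beginning of the $k$-th block, and put
\[
g_k=G_{-i}\phi_k,\qquad h_k=G_1\phi_k,\qquad R_k=-\phi_k(T)/g_k(T).
\]
By Lemma \ref{line}(a),
\begin{equation}\label{wedge}
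\im(\bar\phi_kg_k)=-\sin(t/2),\qquad \im(\bar\phi_kh_k)=-\cos(t/2).
\end{equation}
Thus $R_k$ is real whenever $g_k(T)\neq0$. Direct substitution in \eqref{G} shows that
\[
\phi_0=ie^{it/2},\qquad g_0=i(1-e^{it/2}),\qquad g_0(T)=2i,\qquad R_0=1/2.
\]

Assume inductively that $\Vert g_k-g_0\Vert_{C^1}\le1-2^{-k}$ and $R_k>0$. Then $1\le|g_k(T)|\le3$. The $k$-th block has two parts.

\begin{itemize}
\item[(A)] We make three moves with parameters $R_k$, $-2R_k$ and $R_k$. Their targets are $\phi_k+R_kh_k$, $\phi_k-R_kh_k$ and $\phi_k$. This part is always omitted for Theorem \ref{thm2}. For Theorem \ref{thm3}, it is included exactly when $k\ge k_0$ and $\phi_k+sh_k$ has no zeros for $|s|\le R_k$.
\item[(B)] We make one move with parameter $-iR_k/2$. Its target is $\phi_k+\frac12R_kg_k$.
\end{itemize}

The pair $(\phi_k,-iR_k/2)$ is admissible. Indeed, let $0\le s\le R_k/2$. The function $\phi_k+sg_k$ does not vanish on $(0,T)$ by Lemma \ref{line}(a). Its imaginary part at $0$ is $1$, and its value at $T$ is $(s-R_k)g_k(T)\ne0$.

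If every move reached its target exactly, then Lemma \ref{line}(b) would show that all moves of the block are admissible, and that $g_{k+1}=g_k$ and $R_{k+1}=R_k/2$. A block has at most four moves, admissibility is open, and $G_cf$ is continuous in $f$. Hence, by Proposition \ref{move}(a), we can choose the $L_j$ successively so large that every move is admissible, every target is reached within $2^{-k}$ in $C^1[0,T]$, and
\begin{equation}\label{block}
\Vert g_{k+1}-g_k\Vert_{C^1}\le2^{-k-1},\qquad 0<R_{k+1}\le\tfrac23R_k.
\end{equation}
This continues the induction.

Each $L_j$ may be increased freely at the time it is chosen, and we impose three further conditions. First, $L_j\ge3/\varepsilon$. Second, the error $o(1)$ in Proposition \ref{move}(b) is at most $2^{-j}$. The third condition prevents later moves from changing what has been achieved at time $T$. Put
\[
\Gamma_j(t,x)=\int_0^x\xi_j(t,e^{iy})\,dy.
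\]
Once $\xi_j$ is known, choose $0<x_j<2^{-j}$ such that
\begin{equation}\label{xj}
\Big|\frac{\Gamma_j(T,x_j)}{x_j}-f_j(T)\Big|\le2^{-j}|f_j(T)|,\qquad
\Big|\frac{\partial_t\Gamma_j(T,x_j)}{x_j}-\dot f_j(T)\Big|\le2^{-j}.
\end{equation}
Using Proposition \ref{move}(c), we require that, on $[0,T]\times[0,2\pi]$,
\begin{equation}\label{freeze}
|\Gamma_{j+1}-\Gamma_j|+|\partial_t\Gamma_{j+1}-\partial_t\Gamma_j|
\le2^{-j}\min_{l\le j}\big(x_l\min(1,|f_l(T)|)\big).
\end{equation}

By \eqref{block}, $\sum R_k\le3/2$, and hence $\sum|c_j|<\infty$. We define
\begin{equation}\label{data}
\xin=iz+\sum_{j\ge0}\re(c_jZ_{L_j}).
\end{equation}

\begin{lemma}\label{initial}
The function $\xin$ belongs to $B_1$, is real-analytic on $\Sb\setminus\{1\}$, and satisfies $\sup|\xin-iz|<\varepsilon$. If part {\rm(A)} is always omitted, then $\xin$ is Dini continuous.
\end{lemma}

\begin{proof}
We use Lemma \ref{ZL}. The series converges in $B_1$ because $\sum|c_j|<\infty$. On $\Sb$ we have $\overline{Z_L(z)}=Z_L(1/z)$, so the series also converges locally uniformly on $\mathbb C\setminus[0,\infty)$ to a holomorphic function.

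A move of type (B) adds $\frac12R_k\im Z_{L_j}$. These terms have summable Dini integrals, and their sum is at most $\frac34\cdot\frac\pi2\cdot\frac\varepsilon3<\varepsilon/2$ in absolute value. The moves of type (A) add at most $\sum_{k\ge k_0}4R_k\le6(2/3)^{k_0}<\varepsilon/2$.
\end{proof}

\begin{proposition}\label{limit}
The sequences $\phi_k$ and $g_k$ converge in $C^1[0,T]$ to functions $f$ and $g$. The function $f$ has no zeros on $[0,T)$, and
\begin{equation}\label{atT}
f(T)=0,\qquad \dot f(T)\,\overline{g(T)}=-i/2.
\end{equation}
Moreover, $\xin\in\cU$, and the solution $\xi$ with this initial value exists in $\cU$ on $[0,T)$ and has marked tangent $f$. In the construction for Theorem \ref{thm3}, part {\rm(A)} occurs in all but finitely many blocks.
\end{proposition}

\begin{proof}
The convergence follows from \eqref{block} and from
\[
\Vert\phi_{k+1}-\phi_k-\tfrac12R_kg_k\Vert_{C^1}\le2^{-k}.
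\]
In the limit, $\im f(0)=1$ and $\im(\bar fg)=-\sin(t/2)$, so $f$ has no zeros on $[0,T)$. Since $\phi_k(T)=-R_kg_k(T)$, we have $f(T)=0$. Equation \eqref{G} with $c=-i$ passes to the limit, and at $t=T$ it gives the second identity in \eqref{atT}.

Fix $T'<T$. On $[0,T']$, the $\phi_k$ are bounded in $C^1$ and bounded away from zero. By \eqref{G}, the $h_k$ are then bounded in $C^1[0,T']$, so $R_kh_k\to0$ there. This has two consequences.

First, by \eqref{wedge}, $\phi_k+sh_k$ can vanish only at $t=\pi$. Taking $T'=\pi$, we see that it does not vanish for $|s|\le R_k$ when $k$ is large. This proves the last assertion.

Second, the whole sequence $f_j$ tends to $f$ in $C^1[0,T']$. Hence \eqref{small} applies, with one value of $N$, to all but finitely many moves. For these moves, Proposition \ref{move}(b) gives
\[
\sup_{[0,T']}\big(\Vert\xi_{j+1}-\xi_j\Vert+\Vert1/E\xi_{j+1}-1/E\xi_j\Vert\big)\le C_N|c_j|+2^{-j}.
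\]
The right-hand side is summable. Thus $\xi_j$ and $1/E\xi_j$ converge uniformly on $[0,T']$. The limit $\xi(t)$ of $\xi_j(t)$ has $E\xi(t)$ invertible, and so it lies in $\cU$. It satisfies the integral form of \eqref{ode}, with $\xi(0)=\xin$ and $\xi(t,1)=f(t)$.
\end{proof}

\section{The singular time}\label{s8}

It remains to read off the behavior of the patch at $T=2\pi$. Let $\gamma(t)=X_t\circ\gamma(0)$ be the Lagrangian parametrization given by the Yudovich flow, which is defined for all $t$. Put
\[
\Gamma(t,x)=\gamma(t,e^{ix})-\gamma(t,1),
\]
so that $\partial_t\Gamma(t,x)=u(t,\gamma(t,e^{ix}))-u(t,\gamma(t,1))$.

By \eqref{freeze}, $\Gamma_j$ and $\partial_t\Gamma_j$ converge uniformly on $[0,T]\times[0,2\pi]$. Their limits are $\Gamma$ and $\partial_t\Gamma$ for $t<T$ by Proposition \ref{limit}, and hence also for $t=T$ by continuity. Summing \eqref{freeze} over the moves from $j$ on and using \eqref{xj}, we obtain, as $j\to\infty$,
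\begin{equation}\label{chord}
\Gamma(T,x_j)=x_jf_j(T)\,(1+o(1)),\qquad
\partial_t\Gamma(T,x_j)=x_j\big(\dot f_j(T)+o(1)\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
We take \eqref{data} with part (A) omitted. The properties of $\xin$ and statement (1) are contained in Lemma \ref{initial} and Proposition \ref{limit}.

For $t<T$, we have $\dot f=\partial_x(u\circ\gamma)$ at $z=1$, and so $\Lip u(t)\ge|\dot f(t)|/|f(t)|$. By \eqref{atT}, $f$ has a simple zero at $T$. Hence $(T-t)|\dot f(t)|/|f(t)|\to1$, which gives the first part of (2).

Now let $j$ run through the indices at which blocks begin. Then $f_j(T)\to0$ and $\dot f_j(T)\to\dot f(T)\ne0$. By \eqref{chord}, the difference quotients $|\partial_t\Gamma(T,x_j)|/|\Gamma(T,x_j)|$ of $u(T)$ tend to infinity. This gives the second part of (2).

Suppose that (3) fails. Since $\gamma$ is uniformly continuous on $[0,T]\times\Sb$, there is $\delta>0$ such that $\xi(t,e^{ix})$ makes an angle at most $\pi/4$ with $f(t)$ for all $0\le x\le\delta$ and $t<T$. The same is then true of the chord $\Gamma(t,x)$ for $0<x\le\delta$. Letting $t\to T$, we see that $\Gamma(T,x)$ makes an angle at most $\pi/4$ with $-\dot f(T)$.

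However, along the indices just used, \eqref{chord} and $\phi_k(T)=-R_kg_k(T)$ show that the direction of $\Gamma(T,x_j)$ tends to that of $-g(T)$. This direction is perpendicular to $\dot f(T)$ by \eqref{atT}, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We take \eqref{data} with part (A) included. The preceding proof of (1)--(3) applies without change.

For large $k$, let $j'$ and $j''$ be the indices of the solutions obtained after the first and the second move of the $k$-th block. Then
\[
f_{j'}(T)=\phi_k(T)+R_kh_k(T)+O(2^{-k}),\qquad
f_{j''}(T)=\phi_k(T)-R_kh_k(T)+O(2^{-k}).
\]
By \eqref{wedge} at $t=T$, we have $|\phi_k(T)|\,|h_k(T)|\ge1$. Therefore
\[
R_k|h_k(T)|\ge1/|g_k(T)|\ge1/3,
\]
whereas $\phi_k(T)\to0$. It follows that $f_{j'}(T)/f_{j''}(T)\to-1$. By \eqref{chord}, the angle between the chords $\Gamma(T,x_{j'})$ and $\Gamma(T,x_{j''})$ tends to $\pi$.

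Suppose that $\partial\Omega_T$ is a Lipschitz graph near $\gamma(T,1)$. Since $\gamma(T)$ is a homeomorphism of $\Sb$ onto $\partial\Omega_T$, the points $\gamma(T,e^{ix})$ with small $x>0$ lie on one of the two halves into which $\gamma(T,1)$ divides the graph. That half is contained in a cone with vertex $\gamma(T,1)$ and opening less than $\pi$. This contradicts the behavior of the two chords.
\end{proof}

\begin{remark}
In the construction for Theorem \ref{thm2}, each $\xi_j(0)$ is real-analytic on the whole circle, and these functions converge in $B_1$ and in the Dini norm. Nevertheless, the Lipschitz constants of their velocities at time $2\pi$ are unbounded, since they are at least $|\dot f_j(T)|/|f_j(T)|$. Thus the H\"older norm in the a priori estimates of \cite{Ch,BC} cannot be replaced by either of these norms, even for analytic patches that are $C^1$-close to the disk.
\end{remark}

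\begin{remark}
The Euler equation is reversible in time after a reflection of the plane. Hence Theorem \ref{thm3} also provides a patch that is not a Lipschitz domain at $t=0$, but has a $C^1$ boundary and a Lipschitz velocity for $0<t\le2\pi$.
\end{remark}

\begin{remark}
The choice of the $L_j$ is not quantitative, so we obtain no explicit modulus of continuity for $\xin$. The exact threshold between the moduli that guarantee global regularity and those that allow blow-up remains to be determined. The Dini and $B_1$ conditions are asserted only for the initial curve; the class that is propagated on $[0,2\pi)$ is $\cU$.
\end{remark}

\end{document}
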